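\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newenvironment{pf}{\par\noindent\emph{Proof: }}{\hfill$\square$\par\medskip}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Locally Testable LDPC Codes Having Logarithmic Girth and Linear Pseudocodeword Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct binary LDPC codes of any rate below one whose Tanner graphs have bounded degrees and logarithmic girth, and which are locally testable on these same graphs: a word that violates few constraints is close to a codeword. Earlier asymptotically good locally testable codes depend on short cycles. The new graphs also have minimum pseudocodeword weight linear in the block length on the Gaussian channel, both for graph covers and for the minimal deviations of the min-sum computation tree. The constraints are cosets of small subgroups of a matrix group over a twisted polynomial ring. They far outnumber the variables, and we bound their rank using a Frobenius equation. A sparse subset of the constraints then removes all short cycles and leaves the code unchanged.
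\end{abstract}

\section{Introduction}

Three features of a Tanner graph are commonly blamed when iterative decoding fails. The first is short cycles. The second is pseudocodewords of small weight \cite{wi,fkkr,vk}. The third is near-codewords, or trapping sets, which are words that violate few constraints but are not near any codeword \cite{mp,ri}. One would like a family of codes, with fixed rate and bounded degrees, that is free of all three.

Kelley, Sridhara and Rosenthal \cite{ksr} addressed the first two by growing a regular tree and closing it with an algebraic rule. In their codes the minimum pseudocodeword weight $w_{\min}$ equals or approaches the minimum distance $d_{\min}$, but both stay near Tanner's tree bound \cite{ta}, which is sublinear in the block length $n$. They asked for constructions with more tree layers, for larger distances with $w_{\min}=d_{\min}$, and for designs that control the pseudocodewords of the computation tree. The third feature is excluded, in a strong sense, by local testability.

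\begin{definition}
A family of Tanner graphs of bounded degrees is \emph{locally testable} if there is a constant $\kappa>0$ such that every binary word $f$ violates at least $\kappa\dist(f,\C)$ constraints. Here $\C$ is the code of the graph and $\dist$ is the Hamming distance.
\end{definition}

These goals appear to conflict. Koetter and Vontobel showed that a regular graph with variable degree at least three and fewer constraints than variables has sublinear pseudocodeword weight on the additive white Gaussian noise (AWGN) channel \cite{vk}; see also \cite{fkv}. Random LDPC codes are not locally testable \cite{bhr}, and a tester needs many linearly dependent constraints \cite{bgksv}. Both facts call for redundant constraints. The asymptotically good locally testable codes of Dinur, Evra, Livne, Lubotzky and Mozes \cite{dellm}, Panteleev and Kalachev \cite{pk}, and Lin and Hsieh \cite{lh} obtain their redundancy from dependencies of bounded size in a two-dimensional complex, so their graphs have bounded girth. In a graph of logarithmic girth, the tree bound applied to the transposed graph shows that every dependency involves $n^{\Omega(1)}$ constraints. We prove that the three goals are nevertheless compatible, at every rate.

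\begin{thm}\label{main}
There is an absolute constant $c>0$ such that the following holds for every sufficiently large power $k$ of $4$. For infinitely many $n$ there is a Tanner graph with $n$ variable nodes, constraint degree $k$, and variable degrees between $k^5/2$ and $2k^5$, whose binary code $\C$ has these properties.
\begin{enumerate}
\item The rate is at least $1-k^{-c}$.
\item The girth is at least $\frac14\log_k n$.
\item Every word $f\in\F_2^n$ violates at least
\[
\min\{\tfrac14k^5\dist(f,\C),\ k^{-207}n\}
\]
constraints. In particular, the family is locally testable.
\item Every nonzero pseudocodeword has AWGN weight at least $k^{-12}n$, so $d_{\min}\ge k^{-12}n$. The same bound holds for every minimal deviation of depth at least $\log_2 n$ on the computation tree.
\end{enumerate}
\end{thm}

To our knowledge, no asymptotically good locally testable family of unbounded girth was known. The girth in 2) is optimal up to an absolute constant factor, by the Moore bound. Expander codes were known to have linear pseudocodeword weight on the binary symmetric channel (BSC) \cite{fmssw}. Part 4) gives this on the AWGN channel and the computation tree as well.

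The design rate of these graphs is about $1-k^4$, so the rate cannot be obtained by counting constraints. The problem of beating the counting bound is raised in \cite{how} and studied in \cite{dlz}. Kopparty and Tamo \cite{kt} solve it for Tanner codes whose degrees grow polynomially with $n$. Our rate bound uses a finite cover of affine space, defined by an equation of Lang's type \cite{la}, in which the constraints lie on curves of small degree. It was suggested by the supersingular curves on Hilbert modular surfaces \cite{bg}, but the proof does not use that theory.

Several steps adapt known ideas. The passage to high rate uses the monomials of lifted codes \cite{gks}. The eigenvalue bound follows the method of angles between subgroups \cite{ej,ko}. The commuting left and right constraints come from \cite{dellm,pk}, and our bit-flipping argument is a spectral version of the one in \cite{lh}. The count of light syndromes is the contraction argument of Karger, in the form given for codes in \cite{kps}. The use of the local lemma on connected sets follows \cite{bl}.

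Section II fixes terminology. Section III constructs a group with a family of constraints, and bounds its expansion and rank. Section IV defines the code and shows that it is locally testable. Section V selects a Tanner graph of large girth for it. Section VI treats pseudocodewords and min-sum decoding, and Section VII concludes. The interpolation lemma behind the rate bound is proved in the appendix.

\section{Preliminaries}

\subsection{Pseudocodewords and deviations}

A \emph{pseudocodeword} is a nonnegative vector $x$ such that, in every constraint, each entry is at most the sum of the other entries. This cone contains all pseudocodewords arising from finite covers of the graph \cite{vk}. The AWGN weight of $x\neq0$ is
\[
w(x)=\|x\|_1^2/\|x\|_2^2 .
\]
Let $e$ be the least number of entries of $x$ whose sum is at least $\|x\|_1/2$. The BSC weight is $2e$ if this sum can be no more than $\|x\|_1/2$, and $2e-1$ otherwise \cite{fkkr}. By the Cauchy--Schwarz inequality, the BSC weight is at least $w(x)/2-1$, and the support of $x$ has size at least $w(x)$.

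A \emph{minimal deviation} of depth $\ell$ \cite{wi} is a rooted tree with layers $0,\dots,\ell$ whose nodes are labeled by variable nodes. A node with label $v$ in a layer before the last has one child for each constraint at $v$, apart from the constraint through which it was reached. That child is labeled by another variable of the constraint. The weight of the deviation is $w(x)$, where $x_v$ counts the nodes labeled $v$.

\subsection{The local lemma}

The following is the general Lov\'asz local lemma \cite{as}, combined with $1-z\ge e^{-2z}$ for $0\le z\le1/2$.

\begin{lem}\label{lll}
Consider finitely many events, each determined by some of a family of independent random variables. Suppose that the event $\mathcal E$ uses $N_{\mathcal E}$ variables and is given a weight $z_{\mathcal E}\le1/2$. Suppose also that, for each variable, the events using it have total weight at most $\eta$. If
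\[
\Pr[\mathcal E]\le z_{\mathcal E}\,e^{-2\eta N_{\mathcal E}}
\]
for all $\mathcal E$, then with positive probability no event occurs.
\end{lem}

\section{Algebraic Construction}

Throughout, $s$ exceeds a suitable absolute constant, and
\[
q=2^s,\qquad k=q^2,\qquad Q=q^{57},\qquad \lambda=k^{-9}.
\]
The block length $n$ is assumed to be large in terms of $k$.

\subsection{The group and its lines}

Let $K=\F_{q^2}\subset F=\F_{Q^2}$, and write $\bar a=a^Q$ for $a\in F$. Since $57$ is odd, $\bar u=u^q$ for $u\in K$. Fix an integer $N\ge3$. The construction proceeds as follows.

\begin{enumerate}
\item Let $\mathcal O=F[\Pi]/(\Pi^N)$ be the truncated twisted polynomial ring, with $\Pi a=\bar a\Pi$. Let $\RR$ be the ring of $6\times6$ matrices over $\mathcal O$, viewed as $3\times3$ arrays of $2\times 2$ blocks. It is a finite $\F_q$-algebra, and it contains $K$ as scalar matrices.

\item For $y\in\F_Q$ put
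\[
E_y=\begin{pmatrix}y&y^2\\1&y\end{pmatrix},\qquad
W_y=\Big\{\sum_{i\in\mathbb Z/3}a_i\Pi\;e_{i,i+1}\otimes E_y\ :\ a_0,a_1,a_2\in F\Big\},
\]
where the $e_{i,i'}$ are the $3\times3$ matrix units. As $E_y^2=0$, any product of two elements of $W_y$ is zero. Thus $V_y=1+W_y$ is an elementary abelian group of order $Q^6$.

\item Let $G$ be the group generated by all the $V_y$, and let $n=|G|$. The elements of $G$ are the variable nodes.

\item Let $\UU_0$ be the set of subgroups $1+Kw$, where $w$ is a nonzero element of some $W_y$. Each has order $k$, and $|\UU_0|=Q(Q^6-1)/(k-1)$. For $U\in\UU_0$ and $\gamma\in G$, we call $U\gamma$ a \emph{left line} and $\gamma U$ a \emph{right line}.
\end{enumerate}

A word $f\in\F_2^G$ \emph{satisfies} a line if its sum over the line is zero. The space $W=\sum_yW_y$ has dimension $9$ over $F$, and so dimension $m=1026$ over $\F_q$. Its elements satisfy
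\begin{equation}\label{odd}
wu=u^qw\qquad(w\in W,\ u\in K).
\end{equation}

The length $n$ tends to infinity with $N$. Indeed, take $w\in W_y$ and $w'\in W_z$ with $y\ne z$ and all $a_i=1$. The matrix $E_yE_z$ has nonzero trace $(y+z)^2$, so it is not nilpotent. Hence $((1+w)(1+w'))^i$ has the nonzero term $(ww')^i$ in degree $2i$ whenever $2i<N$, and $n\ge N/2$.

\subsection{Expansion}

Define an operator on $\mathbb C^G$ by $(\PP\phi)(\gamma)=\E\,\phi(g\gamma)$, where $U$ is uniform in $\UU_0$ and $g$ is uniform in $U\setminus\{1\}$. Its matrix is symmetric and stochastic.

\begin{thm}\label{spectral}
On functions with sum zero, $\|\PP\|\le\lambda/2$.
\end{thm}

\begin{pf}
Let $X_{i,y}\subset V_y$ be the subgroup in which only $a_i$ may be nonzero. Let $P_{i,y}$ be the orthogonal projection that averages over left translations by $X_{i,y}$. Then $P_y=P_{0,y}P_{1,y}P_{2,y}$ averages over $V_y$.

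Take two of the projections $P_{i,y}$, say $P$ and $P'$. We claim that $\mathbb C^G$ is an orthogonal sum of subspaces, invariant under both, on each of which either $PP'=P'P$ or $\|PP'\|\le1/Q$.

Subgroups with the same index $i$ commute. So we may assume that the subgroups are $X_{i,y}$ and $X_{i+1,z}$. The commutator of their elements with parameters $a$ and $a'$ is $\zeta(a\bar a')$, where
\[
\zeta(b)=1+b\,\Pi^2\,e_{i,i+2}\otimes E_yE_z .
\]
The map $\zeta$ is a homomorphism from $(F,+)$, and its image commutes with both subgroups. Decompose $\mathbb C^G$ according to the character $\chi$ of $F$ by which $\zeta$ acts. If $\chi$ is trivial, then $P$ and $P'$ commute. Otherwise, the element with parameter $a'\ne0$ sends each $X_{i,y}$-invariant vector to an eigenvector for the nontrivial character $a\mapsto\chi(a\bar a')$. Thus $PP'P=P/Q^2$ on this component, which proves the claim.

Put $D=I-P$ and $D'=I-P'$. On a component where $\|PP'\|\le1/Q$ we have $\|P+P'\|\le1+1/Q$, and so $(D+D')^2\succeq(1-1/Q)(D+D')$. It follows that, on the whole space,
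\begin{equation}\label{pair}
\|PP'-P'P\|\le2/Q,\qquad DD'+D'D\succeq-(D+D')/Q .
\end{equation}

Now fix distinct $y_1,y_2,y_3$. Since $E_y$ is quadratic in $y$, every $E_y$ is an $\F_Q$-combination of $E_{y_1},E_{y_2},E_{y_3}$. The nine subgroups $X_{i,y_l}$ therefore generate $G$. Let $\Sigma$ be the sum of the nine operators $I-P_{i,y_l}$, so that $\ker\Sigma$ consists of the constants. Summing (\ref{pair}) over pairs, as in \cite{fnw}, gives $\Sigma^2\succeq(1-8/Q)\Sigma$. Hence $\Sigma\succeq1/2$ on functions with sum zero.

Let $\phi$ be a unit vector with sum zero, and put $v=P_{y_1}P_{y_2}P_{y_3}\phi$. Any one of the nine projections can be moved to the front of this product by at most eight interchanges. So $\|(I-P_{i,y_l})v\|\le16/Q$ for each of them. Therefore $\frac12\|v\|^2\le9(16/Q)^2$, and $\|v\|\le68/Q$.

Let $\bar P=\E_yP_y$. Three random elements of $\F_Q$ fail to be distinct with probability at most $3/Q$. On functions with sum zero we thus have $\|\bar P\|^3=\|\bar P^3\|\le71/Q$, and $\|\bar P\|\le5k^{-9.5}$. Finally, $\bar P\succeq0$ and $\PP=(Q^6\bar P-I)/(Q^6-1)$, which gives the result.
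\end{pf}

\subsection{Rank}

Let $\F$ be an algebraic closure of $K$. Fix an $\F_q$-linear isomorphism $e\mapsto w(e)$ from $\F_q^m$ to $W$. A \emph{lifted line} is a map $K\to\F_q^m\times G$ of the form
\begin{equation}\label{lifted}
u\longmapsto\big(x_0+(u+u^q)e,\ (1+u\,w(e))\gamma\big),
\end{equation}
where $w(e)$ is a nonzero element of some $W_y$. The point of the next lemma is that its degree bound does not depend on $N$.

\begin{lem}\label{interp}
There is an $\F$-vector space $\mathcal V$ of functions $\F_q^m\times G\to\F$ such that:
\begin{enumerate}
\item along every lifted line, each function in $\mathcal V$ agrees with a polynomial in $u$ of degree at most $6mq$;
\item for every $x\in\F_q^m$, restriction maps $\mathcal V$ onto the space of all functions on $\{x\}\times G$.
\end{enumerate}
\end{lem}

The proof is in the appendix. We combine it with the following form of an observation of Guo, Kopparty and Sudan \cite{gks}. Let $\mathcal M$ be the set of $\nu\in\{0,\dots,q-1\}^m$ for which there is an $a\le s-13$ such that the binary digits in positions $a,\dots,a+12$ vanish in every $\nu_l$. Considering disjoint runs of digits, we find that
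\[
|\mathcal M|\ge(1-\epsilon)q^m,\qquad \epsilon=(1-2^{-13m})^{\lfloor s/13\rfloor}.
\]

\begin{lem}\label{monomials}
If $\nu\in\mathcal M$ and $x_0,e\in\F_q^m$, then $\theta\mapsto(x_0+\theta e)^\nu$ agrees on $\F_q$ with a polynomial of degree at most $q-6m-2$.
\end{lem}

\begin{pf}
By Lucas' theorem, each exponent of $\theta$ that occurs is a sum $\sum_li_l$, where the binary digits of $i_l$ are among those of $\nu_l$. Write this sum as $bq+b'$ with $0\le b'<q$. Then $b<m$, and on $\F_q$ the exponent may be replaced by $b+b'$.

Each $i_l$ has residue less than $2^a$ modulo $2^{a+13}$. So $b'$ has residue at most $m(2^a-1)$, and
\[
b+b'\le m+q-2^{a+13}+m(2^a-1)=q-2^a(2^{13}-m)\le q-6m-2 .
\]
\end{pf}

\begin{thm}\label{rank}
The indicator vectors of the left lines span a subspace of $\F_2^G$ of dimension at most $\epsilon n$. The same is true of the right lines.
\end{thm}

\begin{pf}
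Let $\tilde\C$ be the space of functions $\F_q^m\times G\to\F$ whose sum along every lifted line is zero. Take $\nu\in\mathcal M$ and $\varphi\in\mathcal V$. By Lemmas~\ref{interp} and~\ref{monomials}, along a lifted line the product $x^\nu\varphi$ agrees with a polynomial of degree at most
\[
q(q-6m-2)+6mq<q^2-1 .
\]
Such a polynomial sums to zero over $K$. Hence $x^\nu\varphi\in\tilde\C$.

Consider linear maps $\iota:\F^G\to\mathcal V$. For each $x$, the determinant of $\iota$ followed by restriction to $\{x\}\times G$ is a polynomial in $\iota$. It is nonzero by Lemma~\ref{interp}. Since $\F$ is infinite, some $\iota$ makes all $q^m$ determinants nonzero.

For this $\iota$, the map $\psi\otimes\phi\mapsto\psi(x)\,\iota(\phi)$ is an isomorphism from $\F^{\F_q^m}\otimes\F^G$ onto $\F^{\F_q^m\times G}$, because it is block diagonal with invertible blocks. The monomials $x^\nu$ with $\nu\in\mathcal M$ are linearly independent functions on $\F_q^m$. Thus $\dim\tilde\C\ge|\mathcal M|\,n$.

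Translations of the $x$-coordinate preserve $\tilde\C$, and they are generated by $ms$ commuting involutions. In characteristic two, an involution fixes a subspace of at least half the dimension. The functions in $\tilde\C$ that do not depend on $x$ therefore form a space of dimension at least $|\mathcal M|n/q^m\ge(1-\epsilon)n$. These are exactly the functions $G\to\F$ that sum to zero on all left lines.

The rank of a binary matrix is the same over $\F$ and over $\F_2$, so the first assertion follows. Inversion in $G$ exchanges left and right lines, which gives the second.
\end{pf}

\section{A Locally Testable Code}

\subsection{Choice of constraints}

We will keep only a small fraction of the lines. A set of lines that contributes too much rank for its size would not be represented adequately in such a sample, so we first discard such sets.

Let $\LL_0$ be the set of all left lines, so that $|\LL_0|=|\UU_0|n/k$. For a set $Z$ of lines, let $\rk Z$ be the rank of their indicator vectors. The function
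\[
\Psi(Z)=\rk Z-2n|Z|/|\LL_0|\qquad(Z\subset\LL_0)
\]
is submodular, so its minimizers are closed under union. The largest minimizer $\LL_1$ is thus invariant under right translations. It consists of all lines $U\gamma$ with $U$ in some subset $\UU\subset\UU_0$. From $\Psi(\LL_1)\le\Psi(\LL_0)\le-n$ we obtain $|\UU|\ge|\UU_0|/2$.

Let $\LL$ be the disjoint union of the left lines and the right lines of the subgroups in $\UU$. Let $\C\subset\F_2^G$ be the code of words satisfying all of them. Each point lies on $t=2|\UU|$ members of $\LL$, and
\[
k^{198}\le t\le k^{200},\qquad |\LL|=tn/k .
\]
By Theorem~\ref{rank}, the rate of $\C$ is at least $1-2\epsilon\ge1-k^{-c}$. The \emph{syndrome} of a word is the indicator vector, in $\F_2^{\LL}$, of the lines that it violates.

\begin{lem}\label{count}
For every integer $\tau\ge1$, the number of syndromes of weight at most $\tau t/(4k)$ is at most $\max(2,2en/\tau)^\tau$.
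\end{lem}

\begin{pf}
By the minimality of $\Psi(\LL_1)$, deleting a subset $Z$ from $\LL_1$ lowers its rank by at most $2k|Z|/|\UU_0|\le4k|Z|/t$. The same holds for right lines. Therefore
\[
\rk\LL-\rk(\LL\setminus Z)\le4k|Z|/t\qquad\text{for all }Z\subset\LL .
\]
The left side is the dimension of the space of syndromes supported in $Z$. So every $d$-dimensional space of syndromes has support of size at least $dt/(4k)$.

The space of all syndromes has dimension $d_0\le n$, and the lemma is trivial if $d_0\le\tau$. Otherwise, start from this space. Repeatedly choose a uniform coordinate in the support of the current space and pass to the subspace that vanishes there, until the dimension is $\tau$. A fixed syndrome of weight at most $\tau t/(4k)$ survives with probability at least
\[
\prod_{d=\tau+1}^{d_0}(1-\tau/d)=\binom{d_0}{\tau}^{-1}.
\]
Only $2^\tau$ syndromes survive, so there are at most $2^\tau\binom{d_0}{\tau}\le(2en/\tau)^\tau$ such syndromes.
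\end{pf}

Let $\PP_L$ be defined like $\PP$, with $\UU$ in place of $\UU_0$. Let $\PP_R$ be its analogue for right multiplication. Entrywise, $\PP_L\le2\PP$, and $\PP_R$ is $\PP_L$ conjugated by inversion. Theorem~\ref{spectral} gives
\begin{equation}\label{mix}
\langle 1_S,\PP_L1_S\rangle\le3\lambda|S|,\qquad
\langle 1_S,\PP_R1_S\rangle\le3\lambda|S|\qquad\text{whenever }|S|\le\lambda n .
\end{equation}

\subsection{Bit flipping}

Put $\mu=k^{-210}$.

\begin{thm}\label{flip}
If $f$ violates at most $\mu|\LL|$ lines of $\LL$, then $\dist(f,\C)\le2\mu n/k$.
\end{thm}

\begin{pf}
We show that if $f\notin\C$, then some point lies on at least $3t/4$ violated lines. Flipping that bit lowers the number of violated lines by at least $t/2$. A codeword is then reached after at most $2\mu|\LL|/t=2\mu n/k$ flips.

Let $a(\gamma)$ and $b(\gamma)$ be the fractions of left and of right lines through $\gamma$ that are violated. Let $\alpha=\E a$ and $\beta=\E b$, so that $\alpha+\beta\le2\mu$. By symmetry we may assume that $\alpha\ge\beta$, and then $\alpha>0$. For each $U\in\UU$, the set
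\[
S_U=\{\gamma:\ U\gamma\text{ is violated}\}
\]
has density at most $|\UU|\alpha\le t\mu\le\lambda$.

Choose $\gamma\in G$ and $U,U'\in\UU$ uniformly. The sum of $f(g\gamma g')$ over $g\in U$ and $g'\in U'$ can be computed in two orders. So if $U\gamma$ is violated, then one of the following holds:
\begin{itemize}
\item $U\gamma g'$ is violated for some $g'\in U'\setminus\{1\}$;
\item $g\gamma U'$ is violated for some $g\in U$.
\end{itemize}
Apply (\ref{mix}) to the sets $S_U$ in the first case, and use $Ug\gamma=U\gamma$ in the second. This gives
\[
\alpha\le3k\lambda\alpha+k\,\E[ab].
\]
Let $H=\{\gamma:b(\gamma)\ge1/(100k)\}$. Its density is at most $100k\beta\le\lambda$. The points outside $H$ contribute at most $\alpha/100$ to $k\,\E[ab]$, so
\begin{equation}\label{lower}
k\,\E[ab\,1_H]\ge0.98\,\alpha .
\end{equation}

Let $h$ be the number of points of $H$ on a uniform left line, and let $v$ indicate that this line is violated. Then $k\,\E[a1_H]=\E[vh]$ and $vh\le v+h(h-1)$. By (\ref{mix}),
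\[
\E[h(h-1)]\le k^2\cdot3\lambda\cdot100k\beta\le\alpha/100 .
\]
Thus $k\,\E[a1_H]\le1.01\alpha$. In the same way, $k\,\E[b1_H]\le\beta+\alpha/100\le1.01\alpha$.

Comparing these bounds with (\ref{lower}), we find a point of $H$ at which $2ab\ge0.97(a+b)>0$. Since $2ab\le(a+b)^2/2$, this point has $a+b\ge1.94$, as required.
\end{pf}

\section{A Tanner Graph of Large Girth}

The family $\LL$ has many short cycles, and Theorem~\ref{flip} relies on them. We now remove all of them. Put $j=k^5$ and $p=j/t$.

\begin{thm}\label{select}
There is a subfamily of $\LL$, whose members we call \emph{constraints}, with the following properties.
\begin{enumerate}
\item Every point lies in at least $j/2$ and at most $2j$ constraints.
\item The Tanner graph of the constraints has girth at least $\frac14\log_kn$.
\item For every $S\subset G$ with $|S|\le\lambda n$, at most $k|S|$ constraints contain two or more points of $S$.
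\item Every word that violates $y\ge\mu|\LL|$ lines of $\LL$ violates at least $py/2$ constraints.
\end{enumerate}
\end{thm}

\begin{pf}
For $\gamma\ne\gamma'$, let $T(\gamma,\gamma')$ be the number of lines of $\LL$ containing both points, and put $T(\gamma,\gamma)=0$. Thus
\[
T=\tfrac12t(k-1)(\PP_L+\PP_R).
\]
Entrywise, $T$ is at most $2tk$ times the average of $\PP$ and its conjugate by inversion. That average is symmetric and stochastic, and has norm at most $\lambda/2$ on functions with sum zero. Hence
\begin{equation}\label{paths}
T^i(\gamma,\gamma')\le(tk\lambda)^i+(2tk)^i/n\qquad(i\ge1).
\end{equation}

Select each line independently with probability $p$. We apply Lemma~\ref{lll} with $\eta=p/100$ to four types of events. For each type we check the required bound $\Pr[\mathcal E]\le z_{\mathcal E}e^{-pN_{\mathcal E}/50}$. We also check that the events of that type using a given line have total weight at most $p/400$. Note that $p\ge k^{-195}$.

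\emph{Degrees.} For each point, the event is that 1) fails there. It uses $t$ lines, and has probability at most $2e^{-j/8}$ by the Chernoff bounds. Give it weight $e^{-j/20}$. The probability bound holds because $pt=j$. Each line is used by $k$ of these events.

\emph{Cycles.} For each cycle of the incidence graph that contains $L$ lines, where $2\le L\le\frac18\log_kn$, the event is that all its lines are selected. It has probability $p^L$, and we give it weight $(2p)^L$. The number of such cycles through a given line is at most $k^2$ times the largest entry of $T^{L-1}$. By (\ref{paths}), the total weight at a line is at most
\[
2pk^2\sum_L\Big((2jk\lambda)^{L-1}+(4jk)^{L-1}/n\Big)\le2pk^2\big(4k^{-3}+n^{-1/8}\big)\le p/400 .
\]

\emph{Dense sets.} Call $S$ connected if it is connected in the graph with adjacency matrix $T$. For each connected $S$ with $2\le|S|\le\lambda n$, the event is that 3) fails for $S$. It uses the $N_S$ lines that meet $S$ at least twice. By (\ref{mix}),
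\[
pN_S\le3jk\lambda|S|\le|S|.
\]
Its probability is therefore at most $\big(epN_S/(k|S|)\big)^{k|S|}\le e^{-k|S|}$. Give it weight $e^{-k|S|/2}$.

A given point lies in at most $(etk)^i$ connected sets of size $i$. So the total weight at a line is at most $k\sum_{i\ge2}(etk\,e^{-k/2})^i\le p/400$. It is enough to treat connected sets, since the points of $S$ on any one line lie in a single component of $S$.

\emph{Syndromes.} For each syndrome of weight $y\ge\mu|\LL|$, the event is that fewer than $py/2$ lines of its support are selected. It uses $y$ lines and has probability at most $e^{-py/8}$. Give it weight $e^{-py/16}$. The probability bound holds because $\frac18\ge\frac1{16}+\frac1{50}$.

Group these syndromes according to $\tau=\lceil4ky/t\rceil$. Then $\tau\ge4\mu n\ge2$, and so
\[
py\ge j(\tau-1)/(4k)\ge k^4\tau/8 .
\]
By Lemma~\ref{count}, each group contains at most $k^{211\tau}$ syndromes. The total weight of all events of this type is thus at most $\sum_{\tau\ge2}\big(k^{211}e^{-k^4/128}\big)^\tau\le p/400$.

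By Lemma~\ref{lll}, some selection avoids all the events. Each of its cycles contains more than $\frac18\log_kn$ constraints, which gives 2).
\end{pf}

Fix such a selection from now on.

\begin{thm}\label{ltc}
The selected constraints define the code $\C$, and parts 1)--3) of Theorem~\ref{main} hold.
\end{thm}

\begin{pf}
Let $f$ be a word. If it violates at least $\mu|\LL|$ lines, then it violates at least
\[
p\mu|\LL|/2=\mu jn/(2k)\ge k^{-207}n
\]
constraints.

Otherwise, Theorem~\ref{flip} shows that $f$ differs from a nearest word of $\C$ on a set $S$ with $|S|\le\lambda n$. At least $j|S|/2$ edges leave $S$. At most $k^2|S|$ of them enter constraints that meet $S$ more than once. Each remaining edge enters a distinct violated constraint. So $f$ violates at least $(j/2-k^2)|S|\ge\frac14j\dist(f,\C)$ constraints.

This proves part 3). In particular, a word that satisfies all the constraints lies in $\C$, and the converse is clear. The rate was bounded in Section IV, and the girth in Theorem~\ref{select}.
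\end{pf}

\begin{remark}
The proof shows that the graph is a lossless expander. For $|S|\le k^{-9}n$, all but a fraction $2k^{-3}$ of the edges leaving $S$ go to unique neighbors.
\end{remark}

\section{Pseudocodewords and Iterative Decoding}

Let $J$ be the adjacency matrix of the graph on $G$ in which two distinct points are joined if they share a constraint. Two points share at most one constraint, since there are no $4$-cycles. The row sums of $J$ are at most $2jk$. Put $\omega=k/\sqrt{\lambda n}$.

\begin{lem}\label{contract}
Every nonnegative vector $x$ satisfies
\[
\|Jx\|_2\le\tfrac1{10}j\|x\|_2+8j\omega\|x\|_1 .
\]
\end{lem}

\begin{pf}
Let $|S|\le\lambda n$. By part 3) of Theorem~\ref{select}, every subset of $S$ induces a subgraph of average degree at most $k^3$. Removing vertices of least degree one at a time, we can write the principal submatrix $J_S$ as $O+O^{\mathsf T}$. Here $O$ is nonnegative, with row sums at most $k^3$ and column sums at most $2jk$. Hence
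\[
\|J_S\|\le2\sqrt{2jk^4}\le j/10 .
\]

Let $r=\lfloor\lambda n/2\rfloor$. If the $r$ largest entries of a nonnegative vector $z$ are deleted, what remains has Euclidean norm at most $\|z\|_1/\sqrt r$. Take for $S$ the positions of the $r$ largest entries of $x$, together with those of the $r$ largest entries of $Jx$. The part of $Jx$ outside $S$ has norm at most $2jk\|x\|_1/\sqrt r$. The image under $J$ of the part of $x$ outside $S$ obeys the same bound. Therefore
\[
\|Jx\|_2\le\|J_S\|\,\|x\|_2+4jk\|x\|_1/\sqrt r ,
\]
and $r\ge\lambda n/4$ completes the proof.
\end{pf}

\begin{thm}\label{weights}
Part 4) of Theorem~\ref{main} holds.
\end{thm}

\begin{pf}
Let $x$ be a nonzero pseudocodeword. Summing its defining inequalities over the constraints at each point gives $\frac12jx\le Jx$ entrywise. Lemma~\ref{contract} then yields $\|x\|_2\le20\omega\|x\|_1$.

Next take a minimal deviation of depth $\ell\ge\log_2n$, and let $x^{(i)}$ count the labels in layer $i$. Then
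\[
x^{(i+1)}\le Jx^{(i)},\qquad
\|x^{(i+1)}\|_1\ge(j/2-1)\|x^{(i)}\|_1\ge0.4j\,\|x^{(i)}\|_1 .
\]
Put $\rho_i=\|x^{(i)}\|_2/\|x^{(i)}\|_1$. Lemma~\ref{contract} gives $\rho_{i+1}\le\rho_i/4+20\omega$. Since $\rho_0=1$, we have $\rho_i\le4^{-i}+27\omega$. For $x=\sum_ix^{(i)}$ it follows that
\[
\frac{\|x\|_2}{\|x\|_1}\le27\omega+\sum_{i=0}^{\ell}4^{-i}(0.4j)^{i-\ell}\le27\omega+2\cdot4^{-\ell}\le30\omega .
\]
In both cases $w(x)\ge1/(900\omega^2)\ge k^{-12}n$. A nonzero codeword is a pseudocodeword whose AWGN weight is its Hamming weight, so $d_{\min}\ge k^{-12}n$.
\end{pf}

This completes the proof of Theorem~\ref{main}. The bound on deviations has the following consequence for the ordinary min-sum decoder, with no clipping or reweighting.

\begin{cor}
Let a codeword be sent with $\pm1$ signaling, and let a noise vector $z$ with $\|z\|_2^2<k^{-12}n$ be added. After any number $\ell\ge\log_2n$ of iterations, min-sum decoding returns the transmitted codeword. In particular, on the AWGN channel with noise variance less than $k^{-12}$, its block error probability is $e^{-\Omega(n)}$.
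\end{cor}

\begin{pf}
By symmetry we may assume that the all-zero codeword was sent. The decoder input is then a positive multiple of $\mathbf 1+z$, and we may scale it to equal $\mathbf 1+z$.

A message leaving a constraint node is at least the smallest of the signed messages from which it is computed. Unrolling $\ell$ iterations, we see that the decision statistic of each variable is at least $\langle x,\mathbf 1+z\rangle$ for some minimal deviation $x$ of depth $\ell$. By Theorem~\ref{weights},
\[
\langle x,\mathbf 1+z\rangle\ge\|x\|_1-\|x\|_2\|z\|_2>0 .
\]
The last assertion is the usual tail bound for $\|z\|_2^2$.
\end{pf}

\begin{remark}\label{equal}
Exact equality $w_{\min}=d_{\min}$, at linear distance and logarithmic girth, now follows by a simple device. Adjoin a disjoint path representing a repetition code of odd length $L\le k^{-12}n/4$. A nonzero pseudocodeword is a sum $x=x'+x''$, with $x'$ on the old graph and $x''$ constant on the path. Then $\|x\|_2\le\|x\|_1/\sqrt L$. Also, any $e<L/2$ entries of $x$ sum to at most
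\[
\sqrt{e/(4L)}\,\|x'\|_1+(e/L)\|x''\|_1<\|x\|_1/2 .
\]
So $w_{\min}=d_{\min}=L$ on both the AWGN channel and the BSC. This device lowers the distance to meet the pseudocodeword weight, and the path is not locally testable. The substantial statement is the linear bound in Theorem~\ref{main}.
\end{remark}

\section{Conclusions}

Local testability does not require short cycles, even at rates close to one. Tanner graphs that are trees up to logarithmic depth can also have pseudocodeword weights of the same order as the block length, on graph covers and on computation trees. The construction uses two algebraic properties of the lines: their rank is small, and the second eigenvalue of their incidence structure is far below the reciprocal of their size. The second property allows every short cycle to be removed without changing the code.

The degrees and constants obtained here are much too large for practical use. The final selection of constraints is not explicit, and the variable degrees are only nearly equal. It would be interesting to find explicit regular graphs of small degree with the same properties. We also do not know whether $w_{\min}/d_{\min}$ can approach one for good codes without a device like that of Remark~\ref{equal}.

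\appendix

\subsection{\sc Proof of Lemma~\ref{interp}}

We embed $\F_q^m\times G$ in a finite cover of affine space, in such a way that lifted lines lie on curves of small degree. We then lower the growth of polynomials on this cover by repeatedly extracting $q$th roots. This is the Cartier operator, used as in Christol's theorem \cite{ch}. The uniform radius in Step 3 is in the spirit of Fontaine's ramification bounds \cite{fo}.

\emph{Step 1: the cover.} Let $\Lambda$ be a commutative $\F$-algebra. In $\RR\otimes_{\F_q}\Lambda$, write $[\beta]$ for the central element $1\otimes\beta$. Let $\sigma$ be the ring endomorphism that fixes $\RR$ and sends $[\beta]$ to $[\beta^q]$.

The algebra $K\otimes_{\F_q}\F$ has complementary idempotents $\varepsilon_0,\varepsilon_1$ such that $u=[u]\varepsilon_0+[u^q]\varepsilon_1$ for $u\in K\subset\RR$. They are exchanged by $\sigma$. By (\ref{odd}), we have $w\varepsilon_0=\varepsilon_1w$ and $w\varepsilon_1=\varepsilon_0w$ for $w\in W$.

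Extend $w(\cdot)$ linearly to $\Lambda^m$, and put
\[
A(x)=\varepsilon_1w(x),\qquad B(x)=\varepsilon_0w(x),\qquad M(x)=(1+B(x))(1+A(x)).
\]
For all $x,x'$ we have $A(x)A(x')=B(x)B(x')=0$. Hence $M(x)^{-1}=(1+A(x))(1+B(x))$. Both $M$ and $M^{-1}$ are thus polynomials in $x$ of degree at most two, whatever the value of $N$. For $x\in\F_q^m$, the map $\sigma$ exchanges $A(x)$ and $B(x)$.

Consider the equation
\begin{equation}\label{lang}
\sigma(h)=M(x)\,h\qquad(x\in\Lambda^m,\ h\in\RR\otimes\Lambda).
\end{equation}
Write $h$ in coordinates with respect to an $\F_q$-basis of $\RR$. Let $\mathcal S$ be the polynomial ring over $\F$ in the coordinates of $x$ and $h$, modulo the equations (\ref{lang}).

For $x\in\F_q^m$, the solutions over any field containing $\F$ are exactly $h=(1+A(x))\gamma$ with $\gamma\in\RR$. We identify $(x,\gamma)\in\F_q^m\times G$ with this solution. In this way, elements of $\mathcal S$ define functions on $\F_q^m\times G$.

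\emph{Step 2: the curves.} Take a lifted line (\ref{lifted}), and write $w=w(e)$, $A=A(e)$, $B=B(e)$. Since $w^2=0$, we have $AB=\varepsilon_1w^2=0$, and likewise $BA=0$. For $\beta\in\Lambda$ put
\begin{equation}\label{curve}
a=\beta+\beta^q,\qquad x=x_0+ae,\qquad h=(1+A(x_0))(1+[\beta]w)\gamma .
\end{equation}
Then
\begin{align*}
M(x)h&=(1+B(x_0))(1+[a]B)(1+[a]A)(1+[\beta]w)\gamma\\
&=(1+B(x_0))(1+[\beta^q]w)\gamma=\sigma(h).
\end{align*}
So (\ref{curve}) is a polynomial curve of solutions.

If $\beta=u\in K$, then $a\in\F_q$, and
\[
h=(1+A(x))(1+[u^q]A+[u]B)\gamma=(1+A(x))(1+uw)\gamma .
\]
Under the identification of Step 1, the curve therefore restricts on $K$ to the lifted line.

\emph{Step 3: local solutions on a uniform disc.} Let $\Omega\supset\F$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value. Nonzero elements of $\F$ have absolute value $1$. Give $\Omega^m$ and $\RR\otimes\Omega$ the maximum norm on coordinates. The latter norm is submultiplicative, and $|\sigma(h)|=|h|^q$.

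Fix a solution $(x,h)$ over $\Omega$, and put $\rho=\max(1,|x|)$. From (\ref{lang}) we get $|h|^q\le\rho^2|h|$. Hence $|h|\le\rho$ and $|\sigma(h)|\le\rho^3$.

Choose a radius $r<\rho^{-5}$ in the value group of $\Omega$. Let $\mathbb T$ be the algebra of power series in $z=(z_1,\dots,z_m)$ that converge on the polydisc $|z|\le r$. It is complete for the norm
\[
\Big\|\sum_\nu c_\nu z^\nu\Big\|=\max_\nu|c_\nu|r^{|\nu|},
\]
where $|\nu|=\sum_l\nu_l$. This norm equals the supremum norm on the polydisc \cite[Sec.~5.1.4]{bgr}.

On elements $\xi\in\RR\otimes\mathbb T$ without constant term, define
\[
\Phi(\xi)=\big(M(x+z)^{-1}-M(x)^{-1}\big)\sigma(h)+M(x+z)^{-1}\sigma(\xi).
\]
The first term has norm at most $\theta=\rho r\cdot\rho^3<\rho^{-1}$. On the ball $\|\xi\|\le\theta$, the second term is additive and has norm at most $\rho^2\theta^{q-1}\|\xi\|$. Since $\rho^2\theta^{q-1}<1$, the map $\Phi$ is a contraction of this ball. Its fixed point $\xi(z)$ has $\xi(0)=0$, and $(x+z,\,h+\xi(z))$ solves (\ref{lang}) over $\mathbb T$.

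\emph{Step 4: lowering the growth.} For $\kappa\ge0$, say that $\varphi\in\mathcal S$ has \emph{growth at most $\kappa$} if
\[
|\varphi(x,h)|\le\max(1,|x|)^\kappa
\]
at every solution over $\Omega$. These elements form an $\F$-vector space. Since $|h|\le\rho$, every element of $\mathcal S$ has finite growth.

Fix $x_0\in\F_q^m$, and let $I=\{0,\dots,q-1\}^m$. The relation $h=M(x)^{-1}\sigma(h)$ shows that $\mathcal S$ is generated, as a ring, by the coordinates of $x$ and by $q$th powers. So every $\varphi\in\mathcal S$ can be written as
\begin{equation}\label{cartier}
\varphi=\sum_{\nu\in I}(x+x_0)^\nu\varphi_\nu^{\,q},\qquad\varphi_\nu\in\mathcal S .
\end{equation}
We claim that if $\varphi$ has growth at most $\kappa$, then $\varphi_0$ has growth at most $(\kappa+6m(q-1))/q$.

To see this, fix a solution $(x,h)$. Use Step 3 to expand
\[
\varphi(x+z,h+\xi(z))=\sum_\nu c_\nu z^\nu .
\]
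Every point of the polydisc gives a solution with $|x+z|\le\rho$. Therefore $|c_\nu|\le\rho^\kappa r^{-|\nu|}$.

Modulo $z_1^q,\dots,z_m^q$, the $q$th power of a series equals the $q$th power of its constant term. So (\ref{cartier}) gives the polynomial identity
\[
\sum_{\nu\in I}c_\nu z^\nu=\sum_{\nu\in I}(x+x_0+z)^\nu\,\varphi_\nu(x,h)^q .
\]
Evaluate it at $z=x+x_0$. The right side becomes $\varphi_0(x,h)^q$, and thus
\[
|\varphi_0(x,h)|^q\le\rho^\kappa(\rho/r)^{m(q-1)} .
\]
Letting $r$ tend to $\rho^{-5}$ proves the claim.

\emph{Step 5: interpolation.} The set of solutions above $x_0$ is finite. Choose $\varphi\in\mathcal S$ equal to $1$ at one of them and to $0$ at the others. On this set, (\ref{cartier}) reads $\varphi=\varphi_0^q$, so $\varphi_0$ takes the same values there. Replace $\varphi$ by $\varphi_0$ and repeat. By Step 4, the growth bounds converge to $6m$. After finitely many steps we have an element with the same values above $x_0$ and with growth at most $6m+1/(2q)$.

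Let $\mathcal V$ be the space of functions on $\F_q^m\times G$ defined by the elements of growth at most $6m+1/(2q)$. We have just proved property 2) of the lemma.

For property 1), substitute the curve (\ref{curve}) into such an element. The result is a polynomial in $\beta$ over $\F$. For $|\beta|>1$ we have $|x|\le|\beta|^q$, so this polynomial is bounded by $|\beta|^{6mq+1/2}$. Its degree is therefore at most $6mq$. By Step 2, its values on $K$ are the values of the function along the lifted line. \hfill$\square$

\subsection{\sc Table of code parameters}

The bounds for the graphs of Theorem~\ref{main} are collected below. No attempt has been made to optimize the exponents.

\begin{center}
\begin{tabular}{|l|c|l|}
\hline
Parameter & Bound & Source\\
\hline\hline
constraint degree & $k$ & Section III\\
variable degree & between $k^5/2$ and $2k^5$ & Theorem~\ref{select}\\
rate & $\ge1-k^{-c}$ & Theorem~\ref{rank}\\
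girth & $\ge\frac14\log_kn$ & Theorem~\ref{select}\\
testability constant $\kappa$ & $\ge k^{-207}$ & Theorem~\ref{ltc}\\
$d_{\min}$ and AWGN $w_{\min}$ & $\ge k^{-12}n$ & Theorem~\ref{weights}\\
BSC $w_{\min}$ & $\ge\frac12k^{-12}n-1$ & Theorem~\ref{weights}, Section II\\
\hline
\end{tabular}
\end{center}

\end{document}
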